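\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\A}{\mathcal A}
\renewcommand{\H}{\mathcal H}
\newcommand{\R}{\mathcal R}
\newcommand{\DF}{\mathfrak D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bP}{\mathbf P}
\newcommand{\bL}{\mathbf L}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Plancherel formula for real quantum groups]{The Plancherel formula for the principal series of real semisimple quantum groups}
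\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Plancherel measure on the principal series of De Commer's $q$-deformation of an arbitrary real semisimple group. The density is a quantum Weyl denominator times one elliptic function for each positive real root. This is the complete Plancherel formula precisely when the group has one conjugacy class of Cartan subgroups. In particular, the theorem of Voigt and Yuncken extends from complex groups to $\SL(n,\mathbb H)$, $\Spin(2n+1,1)$ and $E_{6(-26)}$. For all real forms we prove the type I property and an inversion formula on shifted contours.
\end{abstract}

\maketitle

\section{Introduction}

Real semisimple quantum groups were introduced by De Commer \cite{DC}, building on his work with Dzokou Talla \cite{DCDT}. The maximal compact subgroup of a real semisimple group $G$ is replaced by one of Letzter's coideal subalgebras, and the convolution algebra of $G_q$ is the Drinfeld double of this coideal. If $G$ is complex, the result is the Drinfeld double of a compact quantum group.

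In the complex case the Plancherel formula is due to Voigt and Yuncken \cite{VY}, and for the quantum Lorentz group to Buffenoir and Roche \cite{BR}. Beyond this case, the regular representation seems to have been decomposed only for quantum $\SL(2,\mathbb R)$, see \cite{DC2} and the related paper \cite{GE}. For other real forms there are results on particular $K$-types. Zonal spherical functions are Macdonald--Koornwinder polynomials by work of Letzter \cite{L1}, \cite{L2}, Schl\"osser \cite{Sch} and Han \cite{Han}. One dimensional $K$-types and certain matrix valued examples are treated in \cite{Me}, \cite{MS}, \cite{Sch}.

Our main result, Theorem \ref{main}, gives the Plancherel measure on the principal series for all real forms. The density is the quantum Weyl denominator of the complexified Lie algebra, multiplied by an elliptic function for each positive real root. These elliptic functions take the place of the factors $\tanh$ and $\coth$ in Harish-Chandra's formula. We show that this measure accounts for the whole regular representation if and only if $G$ has one conjugacy class of Cartan subgroups. We thus obtain the complete Plancherel formula for the largest class of groups for which it can have the form found in \cite{VY}. Besides the complex groups, the noncompact simple members of this class are $\SL(n,\mathbb H)$, $\Spin(2n+1,1)$ and $E_{6(-26)}$.

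For every $G$ we also prove that $G_q$ is of type I, and we give an exact inversion formula in terms of nonunitary principal series. In real rank one we deduce that $G_q$ has discrete series exactly when $G$ does. We do not, however, parametrize the discrete and intermediate series or compute their individual formal degrees. When $G$ has real roots, these series are accounted for only through the inversion formula.

The proof in \cite{VY} uses the BGG resolution of the trivial representation. We start from the trivial $K$-type instead. The Plancherel trace is compatible with partial traces over finite dimensional modules, so it is determined by its restriction to spherical functions. The key step is a formula for the Fourier transform of a partial trace, which we check on a Zariski dense set of finite dimensional representations. A contour shift then identifies the Plancherel trace on a large ideal. By positivity, it remains only to compare total masses, and no residue has to be computed. The underlying ideas are the translation principle \cite{Z}, the partial trace property of modified traces \cite{GKP}, and the shifted contours in Opdam's trace formula for affine Hecke algebras \cite{Op}.

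Section \ref{secprelim} contains the definitions and the results on spherical functions that we use. In Section \ref{secrep} we construct the principal series and prove the partial trace formula. The type I property is deduced in Section \ref{secabstract}, and the main theorem is proved in Section \ref{secmain}. Special cases are discussed in Section \ref{secremarks}.

Inner products are linear in the second variable, and we write $v^*=\langle v,\cdot\,\rangle$. We put $(a_1,\dots,a_k;r)_\infty=\prod_i\prod_{j\ge0}(1-a_ir^j)$.

\section{Preliminaries}\label{secprelim}

Fix $q=e^h\in(0,1)$ and put $\hbar=h/2\pi$. Let $\fg$ be a complex semisimple Lie algebra with simple roots $\alpha_i$ for $i\in I$, positive roots $\Delta^+$, half-sum of positive roots $\rho$ and weight lattice $\bP$. Short roots have squared length $2$. For $U_q=U_q(\fg)$ we keep the conventions of \cite{VY}, so that
\[
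\hat\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\quad
\hat\Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i,\quad E_i^*=K_iF_i,
\]
and $\hat S^2(x)=K_{2\rho}xK_{-2\rho}$. A \emph{$U_q$-module} will be a finite dimensional $*$-representation with weights in $\bP$. The elements $K_\lambda$ for $\lambda\in\CC\otimes\bP$, and the compact torus $T$ dual to $\bP$, act on such modules. We write $V(\gamma)$ for the irreducible module with highest weight vector $v_\gamma$. We put $\tr_q=\tr(K_{-2\rho}\,\cdot)$ and recall that
\[
\dim_qV(\gamma)=\frac{D(\gamma+\rho)}{D(\rho)},\qquad
D(\lambda)=\prod_{\alpha\in\Delta^+}\bigl(q^{(\alpha,\lambda)}-q^{-(\alpha,\lambda)}\bigr).
\]

The $R$-matrix $\R=\R_1\otimes\R_2$ multiplies a tensor of vectors of weights $\gamma,\eta$ by $q^{(\gamma,\eta)}$, up to terms in which the first weight is raised and the second lowered. The braiding $c_{V,N}=\mathrm{flip}\circ\R:V\otimes N\to N\otimes V$ satisfies $c_{V,N}^*=c_{N,V}$.

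Matrix coefficients of $U_q$-modules form a $*$-algebra with $(aa')(x)=a(x_{(1)})a'(x_{(2)})$ and $a^*(x)=\overline{a(\hat S(x)^*)}$. This product is opposite to the one in \cite{VY}. Let $\phi$ be the Haar state. Coefficients of inequivalent irreducible modules are orthogonal. For a unit vector $u\in V(\gamma)$, the functions $a_v(x)=\langle u,xv\rangle$ satisfy
\begin{equation}\label{schur}
\phi(a_v^*a_w)=\frac{\langle u,K_{-2\rho}u\rangle\langle v,w\rangle}{\dim_qV(\gamma)},\qquad
\phi(a_wa_v^*)=\frac{\langle v,K_{2\rho}w\rangle}{\dim_qV(\gamma)},
\end{equation}
see \cite[Chapter 11]{KS}.

Now let $G$ be a real form of the simply connected complex group with Lie algebra $\fg$. Its Satake diagram consists of a set $I_\bullet\subset I$ and an involution $i\mapsto\bar\imath$. The Cartan involution acts on $\bP$ and $T$, with $\Theta\alpha_i=-w_\bullet\alpha_{\bar\imath}$, where $w_\bullet$ is the longest element for $I_\bullet$. Write $\lambda=\lambda_\fm+\lambda_\fa$ for the decomposition into eigenvectors of $\Theta$ with eigenvalues $1$ and $-1$, and let $\fa^*$ be the real span of $\bP_\fa$.

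We denote by $\Sigma\subset\fa^*$ the restricted root system, by $m_\beta$ its multiplicities and by $W$ its Weyl group. We identify $W$ with the group of Weyl group elements of $\fg$ which commute with $\Theta$ and preserve $\{\alpha_i\mid i\in I_\bullet\}$. Let $\Delta^+_{\rm re}$ be the set of positive roots which are \emph{real}, that is, satisfy $\Theta\alpha=-\alpha$. It is empty iff $G$ has one conjugacy class of Cartan subgroups.

The lattice $\bL=(1-\Theta)\bP$ is the annihilator of $T^\Theta$. It is the classical lattice of spherical weights, and consists of all $\kappa\in\bP\cap\fa^*$ such that $(\kappa,\alpha_i^\vee)$ is even for every real simple root. Let $\bL^+$ be its dominant part and $\bL^\vee\subset\fa^*$ its dual lattice. We view $\CC[\bL]$ as the span of the functions $q^{(\kappa,\lambda)}$ on the complex torus
\[
\TT=\fa^*_\CC/i\hbar^{-1}\bL^\vee.
\]
The compact form of $\TT$ is $i\fa_q^*$, where $\fa_q^*=\fa^*/\hbar^{-1}\bL^\vee$ carries the Haar probability measure $d\nu$.

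Let $B=U_q(\mathfrak k)$ be the standard quantum symmetric pair subalgebra, see \cite{Ko}, \cite[Section 5]{DC}. It is generated by the $E_i,F_i$ for $i\in I_\bullet$, the $K_\gamma$ for $\gamma\in\bP^\Theta$, and
\[
B_i=F_i+\varsigma_i\,T''_{w_\bullet,1}(E_{\bar\imath})K_i^{-1},\qquad i\notin I_\bullet,
\]
where $T''_{w_\bullet,1}$ is Lusztig's automorphism. Each parameter $\varsigma_i$ is a constant times a fixed power of $q$, normalized so that $B^*=B$ and $|\varsigma_i|=|\varsigma_{\bar\imath}|$. We have $\hat\Delta(B)\subset U_q\otimes B$, so $1_V\otimes S$ is $B$-linear whenever $S$ is.

Since $B_i-F_i$ raises weights, induction on the depth of a weight gives
\begin{equation}\label{cyclic}
V(\gamma)=Bv_\gamma.
\end{equation}
Hence the space $V(\gamma)^B$ of invariant vectors has dimension at most one, and its nonzero elements are not orthogonal to $v_\gamma$.

Let $\Sigma_0^+$ be the set of positive $\beta\in\Sigma$ with $2\beta\notin\Sigma$. Whenever such a root is fixed we abbreviate
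\begin{equation}\label{abbr}
p=q^{(\beta,\beta)/2},\qquad z=q^{(\beta,\lambda)},\qquad m=m_\beta,\qquad l=\tfrac12m_{\beta/2}.
\end{equation}
Here $l$ is an integer, $m$ is odd iff $\beta$ is a real root, and $l=0$ if $m$ is even. Define
\begin{equation}\label{weight}
\begin{split}
\nabla(\lambda)&=\prod_{\beta\in\Sigma_0^+}\nabla_\beta(z)\nabla_\beta(z^{-1}),\\
\nabla_\beta(z)&=\frac{(z^2;p^2)_\infty}{(p^{l+m}z,\,p^{l+1}z,\,-p^mz,\,-pz;p^2)_\infty}.
\end{split}
\end{equation}
For $l=0$ the last expression is Macdonald's factor $(z^2;p^4)_\infty/(p^{2m}z^2;p^4)_\infty$. Let $\mu_0$ be the multiple of $\nabla$ with $\int\mu_0(i\nu)\,d\nu=1$. The following theorem collects the known results that we need.

\begin{theorem}\label{spherical}
We have $V(\kappa)^B\ne0$ iff $\kappa\in\bL^+$. For a unit vector $\xi_\kappa\in V(\kappa)^B$ put $\varphi_\kappa(x)=\langle\xi_\kappa,x\xi_\kappa\rangle$ and $\hat\varphi_\kappa(\lambda)=\varphi_\kappa(K_{\lambda-\rho})$. Then the $\hat\varphi_\kappa$ form a basis of $\CC[\bL]^W$, and
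\[
\int_{\fa_q^*}\hat\varphi_\kappa(i\nu)\mu_0(i\nu)\,d\nu=\delta_{\kappa,0}=\phi(\varphi_\kappa).
\]
\end{theorem}

For transcendental $q$, the first assertion and the $W$-invariance are contained in \cite[Theorem 3.4, Corollary 5.4]{L1}. The integral formula holds because the $\hat\varphi_\kappa$ are multiples of the Macdonald--Koornwinder polynomials with weight $\nabla$. For reduced $\Sigma$ this is \cite[Theorem 8.2]{L2}. For nonreduced $\Sigma$ the identification with Koornwinder polynomials is proved in \cite{Sch} and \cite{Han}, and we verify the parameters in Section \ref{secremarks}. These two preprints are not needed if $G$ has no real roots or has real rank one.

The remaining values of $q$ follow by continuity. Indeed, let $V(\kappa)^B\ne0$ for some $q$. Then $\Theta\kappa=-\kappa$ by \eqref{cyclic}. For a real simple root $\alpha_i$, the operator $B_i$ acts on the $\alpha_i$-string through $v_\kappa$ by a tridiagonal matrix with zero diagonal and nonzero adjacent entries. This matrix has a kernel, so $(\kappa,\alpha_i^\vee)$ is even. Thus $\kappa\in\bL^+$. For $\kappa\in\bL^+$, upper semicontinuity gives $\dim V(\kappa)^B=1$ for all $q$. Hence $\hat\varphi_\kappa$ depends continuously on $q$, and its leading coefficient never vanishes.

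A \emph{$K_q$-module} is a $B$-module isomorphic to a direct summand of a $U_q$-module.

\begin{lemma}\label{Kmod}
Let $S:V\to V'$ be a $B$-linear map of $U_q$-modules. Then $S$ commutes with $T^\Theta$, and $\tr_q(S^*S)=\tr_q(SS^*)$.
\end{lemma}

\begin{proof}
The group $T^\Theta$ rescales the generators of $B$, so it preserves the line $\CC\xi_\kappa$. It fixes $v_\kappa$ and therefore fixes $\xi_\kappa$. Moreover $W$-invariance gives
\begin{equation}\label{unimod}
\langle\xi_\kappa,K_{-2\rho}\xi_\kappa\rangle=\hat\varphi_\kappa(-\rho_\fa)=\hat\varphi_\kappa(\rho_\fa)=1.
\end{equation}
Hence every $B$-invariant vector $\zeta$ of a $U_q$-module is fixed by $T^\Theta$ and satisfies $\langle\zeta,K_{-2\rho}\zeta\rangle=\|\zeta\|^2$. Apply this to
\[
\zeta_S=\sum_je^j\otimes SK_{-2\rho}e_j\in V^*\otimes V',
\]
where $e_j,e^j$ are dual bases. For arbitrary linear maps we have $\langle\zeta_S,\zeta_{S'}\rangle=\tr_q(S^*S')$ and $K_\lambda\zeta_S=\zeta_{K_\lambda SK_{-\lambda}}$, and $\zeta_S$ is $B$-invariant iff $S$ is $B$-linear. Both claims follow.
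\end{proof}

Thus $T^\Theta$ acts naturally on $K_q$-modules, and $\tr_q$ defines a trace on their $B$-linear endomorphisms, independent of embeddings. For irreducible $Y$ put $d_Y=\tr_q(1_Y)>0$.

Let $\A$ be the $*$-algebra of matrix coefficients satisfying $a(bx)=\hat\varepsilon(b)a(x)$ for $b\in B$. Under right translation $\A\cong\bigoplus_{\kappa\in\bL^+}V(\kappa)$, where $v\in V(\kappa)$ corresponds to $a_v=\langle\xi_\kappa,\cdot\,v\rangle$. Let $\DF(K_q)=\bigoplus_Y\End(Y)$, summed over the irreducible $K_q$-modules.

\begin{definition}[\cite{DCDT}, \cite{DC}]
The convolution algebra of the real semisimple quantum group $G_q$ is the $*$-algebra $\DF(G_q)=\A\otimes\DF(K_q)$ with the commutation rule
\[
ba=a(\,\cdot\,b_{(1)})\,b_{(2)}
\]
for $a\in\A$ and $b\in B$, the latter viewed as a multiplier of $\DF(K_q)$.
\end{definition}

This algebra has an enveloping $C^*$-algebra $C^*(G_q)$, see \cite[Section 3]{DC}. We define the \emph{Plancherel trace} by
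\[
\tau(a\otimes y)=\phi(a)\sum_Yd_Y\tr_Y(y).
\]
Invariance of $\phi$ shows that $\phi\otimes\id$ is a $\DF(K_q)$-bimodule map, so $\tau$ is positive and faithful. Its GNS-space $L^2(G_q)$ carries the regular representation of \cite{DCDT}. We shall see that $\tau$ is indeed a trace. Replacing $\sum d_Y\tr_Y$ by another faithful positive functional on $\DF(K_q)$ only introduces Duflo--Moore operators.

\section{Representation theory of real quantum groups}\label{secrep}

For a $K_q$-module $Y$, the space $\A\otimes Y$ is a $*$-representation of $\DF(G_q)$, with inner product $\phi(a^*a')$ on $\A$. We put
\[
\H(Y,Z)=\Hom_{\DF(G_q)}(\A\otimes Y,\A\otimes Z)=\Hom_B(Y,\A\otimes Z)
\]
and $\H(Y)=\H(Y,Y)$. The elements of $\H(Y,Z)$ are the $\Hom(Y,Z)$-valued functions $f=[\xi,S]$ on $U_q$ given by
\[
f(x)=(\xi^*x\otimes1)S,\qquad \xi\in X^B,\quad S\in\Hom_B(Y,X\otimes Z),
\]
for some $U_q$-module $X$. Composition is $(gf)(x)=g(x_{(2)})f(x_{(1)})$. The algebra $\H(\CC)$ is spanned by the $\varphi_\kappa$. For $f\in\H(Y)$ the map $(\phi\otimes\id)(f)$ is $B$-linear, and we put $\tau_Y(f)=\tr_q((\phi\otimes\id)(f))$.

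\begin{lemma}\label{adjoint}
Every $f\in\H(Y,Z)$ has an adjoint, given by $f^*(x)=f(\hat S(x)^*K_{-2\rho})^*$, and $\tau_Y(f^*f)=\tau_Z(ff^*)$.
\end{lemma}

\begin{proof}
By \eqref{schur} and \eqref{unimod} we have $\phi(a'a_v)=\phi(a_{K_{-2\rho}v}\,a')$ for $a'\in\A$. So right multiplication by $a_v$ on $\A$ is adjoint to right multiplication by $(a_{K_{-2\rho}v})^*$. This gives the formula for $f^*$.

For the second claim we may assume $f=[\xi_\kappa,S]$ by orthogonality. Then \eqref{schur} and \eqref{unimod} give
\[
\tau_Y(f^*f)=\frac{\tr_q(S^*S)}{\dim_qV(\kappa)},\qquad
\tau_Z(ff^*)=\frac{\tr_q(SS^*)}{\dim_qV(\kappa)},
\]
and Lemma \ref{Kmod} applies.
\end{proof}

Choose minimal projections $e_Y\in\End(Y)\subset\DF(K_q)$. Then $\DF(G_q)e_Y\cong\A\otimes Y$, isometrically after rescaling. Right multiplication identifies $e_Y\DF(G_q)e_Z$ with $\H(Y,Z)$, reversing products and taking $\tau$ to $\tau_Y$ for $Y=Z$. We already know that $\tau(yy')=\tau(y'y)$ when $y\in\DF(K_q)$. Hence Lemma \ref{adjoint} and polarization show that $\tau$ is a trace. In turn, our identifications preserve adjoints.

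Consequently, a nondegenerate $\DF(G_q)$-module $H$ is the same as a contravariant linear functor $Y\mapsto\Hom_B(Y,H)$ on the category $\H$, and unitary modules correspond to $*$-functors. For a $U_q$-module $V$, the algebra $\H(V)$ is opposite to a corner of a matrix algebra over $\DF(G_q)$.

Let $M_q$ stand for the operators $E_i,F_i$ for $i\in I_\bullet$ together with $T^\Theta$. Its irreducible representations are labelled by their highest weights in
\[
\hat M=\{[\eta]\in\bP/\bL\mid(\eta,\alpha_i)\ge0\text{ for }i\in I_\bullet\}.
\]
The group $W$ acts on $\hat M$, and every class has a dominant representative. For $\sigma\in\hat M$ let $Y^\sigma\subset Y$ be the space of vectors of $T^\Theta$-weight $\sigma$ which are killed by the $E_i$ for $i\in I_\bullet$.

We define the \emph{Fourier transform} of $f\in\H(Y,Z)$ by
\[
\hat f(\lambda)=f(K_{\lambda-\rho}).
\]
Invariant vectors have all their weights in $\bL$, so $\hat f\in\CC[\bL]\otimes\Hom(Y,Z)$ and we may replace $\rho$ by $\rho_\fa$. Since $K_{\lambda-\rho_\fa}$ commutes with $M_q$, so does $\hat f(\lambda)$. The transform is multiplicative, and Lemma \ref{adjoint} gives $\widehat{f^*}(i\nu)=\hat f(i\nu)^*$ for $\nu\in\fa_q^*$.

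\begin{definition}
For $(\sigma,\lambda)\in\hat M\times\TT$, the principal series representation $\pi_{\sigma,\lambda}$ on $H_{\sigma,\lambda}=\bigoplus_YY\otimes(Y^\sigma)^*$ corresponds to the functor $Y\mapsto(Y^\sigma)^*$, with $f$ acting by the transpose of $\hat f(\lambda)$.
\end{definition}

This is the $\sigma$-component of the module coinduced from the character $a\mapsto a(K_{\lambda-\rho})$ of $\A$. It is unitary for $\lambda\in i\fa_q^*$, and we then use the same symbols for its completion.

Now fix a $U_q$-module $V$. Let $n_\eta(V)$ be the dimension of the space of vectors of weight $\eta$ killed by the $E_i$ for $i\in I_\bullet$. Sums over $\eta$ will run over the weights with $n_\eta(V)\ne0$. Call $\kappa\in\bL^+$ \emph{deep} if $(\kappa,\alpha_i)$ is sufficiently large for all $i\notin I_\bullet$. By \cite{PRV}, the multiplicity of $V(\kappa+\eta)$ in $V\otimes V(\kappa)$ is the dimension of the space of vectors of weight $\eta$ killed by all $E_i^{(\kappa,\alpha_i^\vee)+1}$. Hence
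\begin{equation}\label{prv}
V\otimes V(\kappa)\cong\bigoplus_\eta V(\kappa+\eta)^{\oplus n_\eta(V)}\qquad\text{for deep }\kappa.
\end{equation}

The partial trace $\Tr_V=\tr_q\otimes\id$ takes $B$-linear maps $V\otimes Y\to V\otimes Z$ to $B$-linear maps $Y\to Z$, since it is built from duality morphisms on the left. For $\varphi=[\xi,\zeta]\in\H(\CC)$ and $f=[\xi,S]\in\H(V)$ we define
\[
\iota(\varphi)=[\xi,c_{X,V}^{-1}(1_V\otimes\zeta)]\in\H(V),\qquad
f^\natural=[\xi,\Tr_V(c_{X,V}S)]\in\H(\CC).
\]
With $\bar\R=\R^{-1}$ this means
\[
\iota(\varphi)(x)=\varphi(x\bar\R_1)\bar\R_2,\qquad f^\natural(x)=\tr_q(\R_2f(x\R_1)).
\]
The identity $(\hat\Delta\otimes\id)(\bar\R)=\bar\R_{23}\bar\R_{13}$ shows that $\iota$ is a homomorphism. Moreover $\widehat{\iota(\varphi)}(\lambda)$ is triangular with respect to weights, with diagonal entry $\hat\varphi(\lambda-\eta_\fa)$ in weight $\eta$.

Call $\lambda\in\TT$ \emph{$V$-regular} if the orbits $W(\lambda-\eta_\fa)$, for weights $\eta$ of $V$, are distinct for distinct $\eta_\fa$. The real parts of the other points lie in finitely many proper affine subspaces. For $V$-regular $\lambda$ let $\Pi_\eta(\lambda)\in\End(V^{[\eta]})$ be the generalized eigenprojection of $\iota(\H(\CC))$ for the character $\varphi\mapsto\hat\varphi(\lambda-\eta_\fa)$. Locally this is an eigenprojection of a single $\widehat{\iota(\varphi)}$, so it is rational in $\lambda$, without poles at $V$-regular points. Distinct elements of a class $\sigma$ have distinct $\fa$-components. Therefore
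\begin{equation}\label{idem}
\tr\Pi_\eta=n_\eta(V),\qquad\sum_{\eta\in\sigma}\Pi_\eta=1_{V^\sigma}.
\end{equation}
Finally, for $\sigma=[\eta]$ put $D_\sigma(\lambda)=D(\eta_\fm+\rho_\fm+\lambda)$. This is a nonzero element of $\CC[\bL]$.

\begin{prop}\label{ptr}
For $f\in\H(V)$ we have $\tau_V(f)=\phi(f^\natural)$ and, as rational functions on $\TT$,
\[
\widehat{f^\natural}(\lambda)=\sum_\eta\frac{D_{[\eta]}(\lambda+\eta_\fa)}{D_0(\lambda)}\,\tr(\hat f\,\Pi_\eta)(\lambda+\eta_\fa).
\]
\end{prop}

\begin{proof}
The Haar state replaces $X$ by its trivial isotypical component, on which the braiding is the flip. This gives the first formula.

For a $U_q$-module $N$, a map $w\in\Hom_B(Y,N)$ and $g=[\xi,S]\in\H(Y)$, put
\[
w\cdot g=(1_N\otimes\xi^*)c_{X,N}(1_X\otimes w)S=\R_2\,w\,g(\R_1)\in\Hom_B(Y,N).
\]
This operation commutes with $U_q$-linear maps applied to $N$. For $N=V(\gamma)$, the form of $\R$ gives
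\begin{equation}\label{top}
v_\gamma^*(w\cdot g)=v_\gamma^*\,w\,g(K_\gamma)=v_\gamma^*\,w\,\hat g(\gamma_\fa+\rho_\fa).
\end{equation}
By \eqref{cyclic}, the map $w$ is determined by $w^*v_\gamma\in Y^{[\gamma]}$. So $w\mapsto v_\gamma^*w$ embeds $\Hom_B(Y,V(\gamma))$ as a submodule of $(Y^{[\gamma]})^*$ with parameter $\gamma_\fa+\rho_\fa$.

For $u\in N^B$, $w\in\Hom_B(V,V\otimes N)$ and $\varphi\in\H(\CC)$ we claim that
\begin{align}
\Tr_V((1_V\otimes u)\cdot f)&=u\cdot f^\natural,\label{id1}\\
(1_V\otimes u)\cdot\iota(\varphi)&=1_V\otimes(u\cdot\varphi),\label{id2}\\
\Tr_V(w\cdot\iota(\varphi))&=\Tr_V(w)\cdot\varphi.\label{id3}
\end{align}
The first two follow on inserting $c_{X,V\otimes N}=(1\otimes c_{X,N})(c_{X,V}\otimes1)$. The third uses in addition
\[
\Tr_V\bigl(c_{X,V}(1_X\otimes A)c_{X,V}^{-1}\bigr)=\tr_q(A)1_X\qquad\text{for }A\in\End(V).
\]
To see this, note that the operator in brackets is $y_{(2)}A\hat S^{-1}(y_{(1)})\otimes\R_1$ with $y=\R_2$, and that $\tr_q(y_{(2)}A\hat S^{-1}(y_{(1)}))=\hat\varepsilon(y)\tr_q(A)$.

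The $V$-regular points $\lambda=\kappa+\rho_\fa$ with $\kappa$ deep are Zariski dense in $\TT$, so it suffices to consider these. Take $N=V(\kappa)$ and $u=\xi_\kappa$. By \eqref{top} we have $u\cdot\varphi=\hat\varphi(\lambda)u$. Choose isometries $j_{\eta,k}:V(\kappa+\eta)\to V\otimes N$, for $1\le k\le n_\eta(V)$, which realize \eqref{prv} as an orthogonal sum. Define elements $w_{\eta,k}$ of $\mathcal E_\eta=\Hom_B(V,V(\kappa+\eta))$ and functionals $\omega_{\eta,k}$ on $\mathcal E_\eta$ by
\[
w_{\eta,k}=j_{\eta,k}^*(1_V\otimes u),\qquad\Tr_V(j_{\eta,k}w)=\omega_{\eta,k}(w)u.
\]
Then \eqref{id1} becomes
\begin{equation}\label{sum}
\widehat{f^\natural}(\lambda)=\sum_{\eta,k}\omega_{\eta,k}(w_{\eta,k}\cdot f).
\end{equation}
The map $\Tr_V(j_{\eta,k}j_{\eta,k'}^*)$ is $U_q$-linear, hence a scalar on $N$. Taking its quantum trace gives
\begin{equation}\label{dual}
\omega_{\eta,k}(w_{\eta,k'})=\delta_{kk'}\frac{\dim_qV(\kappa+\eta)}{\dim_qV(\kappa)}
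=\delta_{kk'}\frac{D_{[\eta]}(\lambda+\eta_\fa)}{D_0(\lambda)}.
\end{equation}

By \eqref{id2} and \eqref{id3}, the $w_{\eta,k}$ and $\omega_{\eta,k}$ are eigenvectors of $\iota(\H(\CC))$ for the character $\varphi\mapsto\hat\varphi(\lambda)$. Now $\mathcal E_\eta$ is a submodule of $(V^{[\eta]})^*$ with parameter $\lambda+\eta_\fa$. In that module the character has algebraic multiplicity $n_\eta(V)$, with eigenprojection $\Pi_\eta(\lambda+\eta_\fa)$, provided $\lambda+\eta_\fa$ is $V$-regular. We may assume this too without losing density. By \eqref{dual} the $w_{\eta,k}$ are then a basis of the generalized eigenspace. The $\omega_{\eta,k}$ vanish on the other generalized eigenspaces of $\mathcal E_\eta$. Hence the sum over $k$ in \eqref{sum} equals $\tr(\hat f\,\Pi_\eta)(\lambda+\eta_\fa)$ times the ratio in \eqref{dual}.
\end{proof}

\begin{theorem}\label{generic}
There is a $W$-invariant set $\TT'\subset\TT$, whose complement is a countable union of proper subvarieties, with the following properties. For $\lambda\in\TT'$ all $H_{\sigma,\lambda}$ are irreducible. For $\lambda,\lambda'\in\TT'$ we have $H_{\sigma,\lambda}\cong H_{\sigma',\lambda'}$ iff $(\sigma',\lambda')\in W(\sigma,\lambda)$.
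\end{theorem}

\begin{proof}
Fix $V$ and a deep $\kappa$. We first show that
\begin{equation}\label{lead}
\Hom_B(V,V(\kappa)\otimes V)\to\End_{M_q}(V),\qquad S\mapsto(v_\kappa^*\otimes1)S
\end{equation}
is bijective. The identity $v\otimes bv_\kappa=b_{(2)}(\hat S^{-1}(b_{(1)})v\otimes v_\kappa)$ and \eqref{cyclic} show that $V\otimes v_\kappa$ generates $V\otimes V(\kappa)$ over $B$. Since $c_{V(\kappa),V}$ maps $v_\kappa\otimes V$ onto $V\otimes v_\kappa$, the former space generates $V(\kappa)\otimes V$. Thus $S^*$ is determined by its restriction to $v_\kappa\otimes V$, and \eqref{lead} is injective. By \eqref{prv} and Theorem \ref{spherical} its source has dimension $\sum_{\eta\in\bL}n_\eta(V^*\otimes V)$, which is also the dimension of its target.

Up to a nonzero scalar, \eqref{lead} is the leading coefficient of the Laurent polynomial family of maps $S\mapsto\widehat{[\xi_\kappa,S]}(\lambda)$. The determinant of this family is therefore nonzero. Hence $\H(V)$ maps onto $\End_{M_q}(V)=\prod_\sigma\End(V^\sigma)$ outside a proper subvariety.

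Remove from $\TT$ these subvarieties for all $V$, the zeros of all $D_\sigma$, and the fixed points of nontrivial elements of $W\ltimes\bP_\fa$, together with all their translates under this group. Let $\TT'$ be the remaining set. Irreducibility on $\TT'$ follows.

Suppose that $H_{\sigma,\lambda}\cong H_{\sigma',\lambda'}$. The characters of $\iota(\H(\CC))$ on $V^\sigma$ are the orbits $W(\lambda-\eta_\fa)$ for $\eta\in\sigma$, with multiplicities $n_\eta(V)$. As $n_{w\eta}(V)=n_\eta(V)$, these data depend only on $W(\sigma,\lambda)$. In comparing them we may thus assume $\lambda'=\lambda+\gamma$ with $\gamma\in\bP_\fa$. Take $V=V(\eta)$ with $\eta\in\sigma$ dominant. Since $W\ltimes\bP_\fa$ acts freely on $\TT'$, there is $\eta'\in\sigma'$ with $n_{\eta'}(V)\ne0$ and $\eta'_\fa=\eta_\fa+\gamma$. So $-\gamma$ is a sum of positive restricted roots, and by symmetry $\gamma=0$. The weight spaces of $V$ with $\fa$-component $\eta_\fa$ span an irreducible $M_q$-module. Therefore $\eta'=\eta$ and $\sigma'=\sigma$.

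Conversely, let $w\in W$. Take $V=V(\eta)$ as before and put $\lambda_0=\lambda-\eta_\fa$. Proposition \ref{ptr} expresses $f\mapsto\widehat{f^\natural}(\lambda_0)$ as a sum of nonzero matrix coefficients of irreducible $\H(V)$-modules. These modules are pairwise inequivalent by the previous paragraph, because an irreducible $H$ is determined by $\Hom_B(V,H)$ if this space is nonzero. One of them comes from $H_{\sigma,\lambda}$. The same applies at $w\lambda_0$, and the two functionals agree by Theorem \ref{spherical}. Linear independence of matrix coefficients gives $H_{\sigma,\lambda}\cong H_{\sigma',\lambda'}$ for some $\sigma'$ and some $\lambda'\in w\lambda+\bP_\fa$. By the previous paragraph and freeness, $(\sigma',\lambda')=(w\sigma,w\lambda)$.
\end{proof}

Note that $i\nu\in\TT'$ for almost all $\nu\in\fa_q^*$.

\section{The abstract Plancherel theorem}\label{secabstract}

Let $\Irr(G_q)$ be the spectrum of $C^*(G_q)$. For $\pi\in\Irr(G_q)$ we write $[\pi:V]=\dim\Hom_B(V,H_\pi)$.

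\begin{theorem}\label{abstract}
We have $[\pi:V]\le\dim V$ for all $\pi\in\Irr(G_q)$ and all $U_q$-modules $V$. In particular $C^*(G_q)$ is liminal, and hence of type I. There is a unique measure $\mu$ on $\Irr(G_q)$, the \emph{Plancherel measure}, such that
\[
\tau(y)=\int\tr\pi(y)\,d\mu(\pi)\qquad\text{for all }y\in\DF(G_q).
\]
The map $y\mapsto(\pi(y))_\pi$ extends to a unitary $L^2(G_q)\to\int^\oplus HS(H_\pi)\,d\mu(\pi)$.
\end{theorem}

\begin{proof}
If $f\in\H(V)$ and $\hat f=0$, then Proposition \ref{ptr} gives $\tau_V(f^*f)=0$, so $f=0$. Thus $\H(V)$ embeds into $\CC[\bL]\otimes\End(V)$ and satisfies the standard polynomial identity of degree $2\dim V$. Its irreducible $*$-representations therefore have dimension at most $\dim V$. Since $\Hom_B(V,H_\pi)$ is zero or irreducible, this proves the estimate. It follows that $\pi(\DF(G_q))$ consists of finite rank operators.

The trace $\tau$ makes $\DF(G_q)$ a Hilbert algebra, and so defines a densely defined lower semicontinuous trace on the separable $C^*$-algebra $C^*(G_q)$. The remaining claims are the decomposition theorem for such traces \cite[8.8.5]{Dix}.
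\end{proof}

\section{The Plancherel formula for real quantum groups}\label{secmain}

For $\beta\in\Sigma_0^+$, in the notation \eqref{abbr}, put $\theta(z)=(z,p^2/z;p^2)_\infty$. If $\beta$ is a real root, let
\[
t_\beta(z)=\frac{\theta(p^lz)\,\theta(-z)}{z\,\theta(p^{l+1}z)\,\theta(-pz)}.
\]
From $\theta(p^2z)=-z^{-1}\theta(z)$ we get $t_\beta(p^2z)=t_\beta(z)$, so $t_\beta$ is an elliptic function.

\begin{theorem}\label{main}
Let $G_q$ be a real semisimple quantum group. For $\sigma=[\eta]\in\hat M$ and $\nu\in\fa_q^*$ put
\[
\mu_\sigma(i\nu)=\frac1C\,\bigl|D(\eta_\fm+\rho_\fm+i\nu)\bigr|
\prod_{\beta\in\Delta^+_{\rm re}}\bigl|t_\beta(q^{(\beta,\,i\nu-\eta)})\bigr|,
\]
where $C>0$ is determined by $\int\mu_0(i\nu)\,d\nu=1$.
\begin{enumerate}
\item[(a)] There is an open set $\Omega\subset\Irr(G_q)$, containing almost all $\pi_{\sigma,i\nu}$, on which the Plancherel measure is the image of the measure $\mu_\sigma(i\nu)\,d\nu$ on $\hat M\times\fa_q^*$. Consequently $y\mapsto(\pi_{\sigma,i\nu}(y))$ extends to an equivariant partial isometry
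\[
Q:L^2(G_q)\to\bigoplus_{\sigma\in\hat M}\int_{\fa_q^*}^\oplus HS(H_{\sigma,i\nu})\,\mu_\sigma(i\nu)\,d\nu
\]
whose range is the space of $W$-invariant sections.
\item[(b)] The map $Q$ is isometric, that is,
\[
\tau(y)=\sum_{\sigma\in\hat M}\int_{\fa_q^*}\tr(\pi_{\sigma,i\nu}(y))\,\mu_\sigma(i\nu)\,d\nu
\]
for all $y\in\DF(G_q)$, iff $G$ has one conjugacy class of Cartan subgroups. Otherwise the complement of $\Omega$ has infinite Plancherel measure.
\item[(c)] Each $\mu_\sigma$ extends meromorphically to $\TT$. For every $G$, every $U_q$-module $V$ and all $f\in\H(V)$,
\[
\tau_V(f)=\sum_\eta\int_{\fa_q^*}\bigl(\tr(\hat f\,\Pi_\eta)\,\mu_{[\eta]}\bigr)(\eta_\fa+\epsilon+i\nu)\,d\nu,
\]
where $\epsilon\in\fa^*$ is small and avoids finitely many hyperplanes.
\end{enumerate}
\end{theorem}

In (a), the group $W$ acts by conjugation with the intertwiners from Theorem \ref{generic}. We begin the proof by comparing the spherical density $\mu_0$ of Section \ref{secprelim} with the Weyl denominator.

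\begin{lemma}\label{density}
The function $e=\mu_0/D_0$ is a constant multiple of $\prod_{\beta\in\Delta^+_{\rm re}}t_\beta(q^{(\beta,\lambda)})$. The meromorphic function
\begin{equation}\label{mudef}
\mu_{[\eta]}(\lambda)=D_{[\eta]}(\lambda)\,e(\lambda-\eta_\fa)
\end{equation}
depends only on $[\eta]$, is holomorphic near $i\fa_q^*$, and restricts there to the density in Theorem \ref{main}.
\end{lemma}

\begin{proof}
Fix $\beta\in\Sigma_0^+$, and write $\doteq$ for equality up to a constant times a power of $z$. Put $s_k(z)=\prod_{j=1}^{k-1}(1-p^{k-2j}z)$.

The roots $\alpha$ with $\alpha_\fa\in\{\beta,\beta/2\}$ belong to a simple real Lie algebra of real rank one. It is $\mathfrak{so}(m+1,1)$ if $l=0$. Otherwise it is $\mathfrak{su}(n,1)$, $\mathfrak{sp}(n,1)$ or $\mathfrak f_{4(-20)}$, with $(l,m)=(n-1,1)$, $(2n-2,3)$ or $(4,7)$. Write $q^{2(\alpha,\rho_\fm)}=p^k$, noting that $\rho_\fm$ is the half-sum of the positive roots for $I_\bullet$. For $\alpha_\fa=\beta$ the exponents $k$ are, in all cases, $0$ and $2m-4j$ for $1\le j<m$. For $\alpha_\fa=\beta/2$ they are
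\[
\begin{array}{ll}
n-2j\text{ for }1\le j<n,\text{ each twice}&\text{for }\mathfrak{su}(n,1),\\
\pm2j\pm1\text{ for }1\le j<n&\text{for }\mathfrak{sp}(n,1),\\
\pm5\pm3\pm1&\text{for }\mathfrak f_{4(-20)}.
\end{array}
\]
These two sets of roots thus contribute $(1-z^2)s_m(z)s_m(-z)$ and $s_{l+1}(z)s_{l+m}(z)/s_m(z)$ to $D_0$, up to $\doteq$. The product $D^\beta$ of their factors satisfies
\begin{equation}\label{Dbeta}
D^\beta(z)\doteq(1-z^2)\,s_{l+m}(z)\,s_{l+1}(z)\,s_m(-z)
\end{equation}
and $D^\beta(z^{-1})=(-1)^mD^\beta(z)$. On the other hand,
\begin{align*}
s_k(z)(p^kz,p^k/z;p^2)_\infty&=\theta(p^{2-k}z)\doteq\theta(p^kz),\\
(z^2,z^{-2};p^2)_\infty&\doteq(1-z^2)\theta(z)\theta(pz)\theta(-z)\theta(-pz).
\end{align*}
Therefore
\begin{equation}\label{quot}
\frac{\nabla_\beta(z)\nabla_\beta(z^{-1})}{D^\beta(z)}\doteq
\frac{\theta(z)\theta(pz)\theta(-z)\theta(-pz)}{\theta(p^{l+m}z)\theta(p^{l+1}z)\theta(-p^mz)\theta(-pz)}.
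\end{equation}
The right hand side is $\doteq1$ for even $m$, and $\doteq t_\beta(z)$ for odd $m$.

Put $r_j(z)=(1-z^{-1})\theta(p^jz)/\theta(p^{j+1}z)$ for $j\in\mathbb Z$. Then $r_{j+2}=pr_j$ and
\[
r_0(z)=\frac{(z,z^{-1};p^2)_\infty}{(pz,p/z;p^2)_\infty},\qquad
r_1(z)=\frac{(pz,p/z;p^2)_\infty}{(p^2z,p^2/z;p^2)_\infty}.
\]
Hence the function
\begin{equation}\label{realfactor}
(z-z^{-1})\,t_\beta(p^jz)=p^{-j}r_{j+l}(z)\,r_j(-z)
\end{equation}
is invariant under $z\mapsto z^{-1}$, and is holomorphic and nonnegative on the unit circle. In particular $t_\beta(z^{-1})=-t_\beta(z)$. Comparing parities under $z\mapsto z^{-1}$, we see that the left hand side of \eqref{quot} is a constant multiple of $1$ or of $t_\beta$, respectively. The roots fixed by $\Theta$ contribute constants to $D_0$. This proves the first claim.

For a real root $\beta$ and $\kappa=(1-\Theta)\gamma\in\bL$, the number $(\kappa,\beta^\vee)=2(\gamma,\beta^\vee)$ is even. So $e$ is invariant under translation by $\bL$, and \eqref{mudef} depends only on $[\eta]$.

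Finally, consider the factors of \eqref{mudef} at $\lambda=i\nu$. A real root contributes \eqref{realfactor} with $j=-(\eta,\beta^\vee)$. A root with $\Theta\alpha=\alpha$ contributes a negative constant, since $(\alpha,\eta+\rho)>0$. The other positive roots come in pairs $\alpha,-\Theta\alpha$, and each pair contributes minus a squared absolute value. So $\mu_\sigma$ has no poles on $i\fa_q^*$, and its phase is independent of $\sigma$ and $\nu$. As $\mu_0\ge0$, we may replace all factors by their absolute values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(c) Since $\mu_0$ is holomorphic near $i\fa_q^*$, Theorem \ref{spherical} gives
\[
\tau_V(f)=\phi(f^\natural)=\int_{\fa_q^*}(\widehat{f^\natural}\mu_0)(\epsilon+i\nu)\,d\nu
\]
for small $\epsilon$. Insert Proposition \ref{ptr} and use \eqref{mudef}. If $\epsilon$ avoids finitely many hyperplanes, no individual term has a pole on the contour.

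(a) Let $\mu'$ be the image of the measure $\mu_\sigma(i\nu)\,d\nu$ in $\Irr(G_q)$. It is defined by Theorem \ref{generic}. Fix $V$ and an open ball in $\fa^*$ containing $0$ and all the points $\eta_\fa+\epsilon$. Only finitely many factors of the infinite products in $\mu_{[\eta]}$ have zeros with real part in this ball. So there is a nonzero $d\in\CC[\bL]$ such that all $d\,\Pi_\eta\,\mu_{[\eta]}$ are holomorphic on the tube over the ball. Multiplying $d$ by its conjugate, we may assume that it is real on $i\fa_q^*$. Then
\[
J_V=\{f\in\H(V)\mid\hat f\in d\,\CC[\bL]\otimes\End(V)\}
\]
is a two-sided $*$-ideal. For $f\in J_V$ we may move all contours in (c) to $i\fa_q^*$, and \eqref{idem} yields
\[
\tau_V(f)=\sum_\sigma\int_{\fa_q^*}\tr(\hat f(i\nu)|_{V^\sigma})\,\mu_\sigma(i\nu)\,d\nu.
\]

Both $\mu$ and $\mu'$ define bounded traces on the completion of $\H(V)$ in the norm coming from $C^*(G_q)$. We have shown that these traces agree on $J_V$, and hence on its closure. The spectrum of this closure is the open set $\Omega_V$ of all $\pi$ such that $J_V$ acts nontrivially on $\Hom_B(V,H_\pi)$. Uniqueness of the decomposition of a trace gives $\mu=\mu'$ on $\Omega_V$. Thus $\mu=\mu'$ on the countable union $\Omega=\bigcup_V\Omega_V$.

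It remains to see that $\mu'$ is concentrated on $\Omega$. Choose $0\ne\varphi\in\H(\CC)$ such that $\hat\varphi$ is divisible by $d(\,\cdot+\eta_\fa)$ for all weights $\eta$ of $V$. This is possible by taking a product over $W$. The triangular matrix $\widehat{\iota(\varphi)}$ is then strictly triangular modulo $d$, so $\iota(\varphi)^{\dim V}\in J_V$. The transform of this element is invertible at almost every $i\nu$. Hence $\pi_{\sigma,i\nu}\in\Omega_V$ for almost all $\nu$ whenever $V^\sigma\ne0$. The statement about $Q$ now follows from Theorems \ref{generic} and \ref{abstract}.

(b) Since $\tau_V(1)=\dim_qV$, part (a) gives
\begin{equation}\label{mass}
\int_{\Irr(G_q)\setminus\Omega}[\pi:V]\,d\mu(\pi)
=\dim_qV-\sum_\eta n_\eta(V)\int_{\fa_q^*}\mu_{[\eta]}(i\nu)\,d\nu.
\end{equation}
Suppose that there are no real roots. Then all $\mu_\sigma$ are Laurent polynomials. For $f=1$ the integrands in (c) are $n_\eta(V)\mu_{[\eta]}$, so the contours can be moved to $i\fa_q^*$. Thus \eqref{mass} vanishes for all $V$. Every $\pi$ has $[\pi:V]>0$ for some $V$, so $\mu$ is concentrated on $\Omega$, and $\mu=\mu'$.

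Now suppose that there is a real root. The conjugates of $\rho$ under the Weyl group of $\fg$ are not orthogonal to this root, so none of them is fixed by $\Theta$. By convexity there is $r<1$ such that $|\eta_\fm|\le rk|\rho|$ for all $k\ge1$ and all weights $\eta$ of $V=V(k\rho)$. The function \eqref{realfactor} depends only on the parity of $j$, so it is bounded on the unit circle uniformly in $j$. Therefore
\[
\mu_{[\eta]}(i\nu)\le C'\prod_{\alpha\in\Delta^+}q^{-|(\alpha,\eta_\fm)|}
\le C'q^{-2|\rho||\eta_\fm|}\le C'q^{-2rk|\rho|^2},
\]
with $C'$ independent of $k$. On the other hand $\dim_qV\ge q^{-2k|\rho|^2}$ and $\dim V=(k+1)^{|\Delta^+|}$. Using $[\pi:V]\le\dim V$ in \eqref{mass}, we obtain
\[
\mu(\Irr(G_q)\setminus\Omega)\ge(k+1)^{-|\Delta^+|}q^{-2k|\rho|^2}-C'q^{-2rk|\rho|^2}.
\]
The right hand side tends to infinity with $k$.
\end{proof}

\section{Further remarks on the main result}\label{secremarks}

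If $G$ has one conjugacy class of Cartan subgroups, the Plancherel formula reads
\[
\tau(y)=\frac1C\sum_{[\eta]\in\hat M}\int_{\fa_q^*}\tr(\pi_{[\eta],i\nu}(y))\,\bigl|D(\eta_\fm+\rho_\fm+i\nu)\bigr|\,d\nu.
\]
For example, let $G=\Spin(2n+1,1)$. Then $\sigma=(\sigma_1,\dots,\sigma_n)$ is a highest weight of $\Spin(2n)$, and the density is a constant multiple of
\[
\dim_q(\sigma)\prod_{j=1}^n\bigl|q^{\sigma_j+n-j+i\nu}-q^{-(\sigma_j+n-j+i\nu)}\bigr|^2,\qquad\nu\in\mathbb R/\hbar^{-1}\mathbb Z.
\]

Next let $G$ be complex, so that $\fg=\fg_0\oplus\fg_0$ and $\Theta(\lambda_1,\lambda_2)=(-\lambda_2,-\lambda_1)$. Then $\DF(G_q)$ is the usual Drinfeld double, compare \cite[Section 1]{DC}, and $d_Y=\dim_qY$. The principal series of \cite{VY} are also coinduced from torus characters of $\A$, and agree with ours up to signs of the parameters. Write $\eta_\fm=\frac12(\gamma,-\gamma)$ and $\nu=\frac12(\nu_0,\nu_0)$. The Weyl denominator formula gives $C=|W|$, and the density becomes
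\[
\frac1{|W|}\prod_{\alpha\in\Delta^+(\fg_0)}\bigl|q^{\frac12(\alpha,\gamma+i\nu_0)}-q^{-\frac12(\alpha,\gamma+i\nu_0)}\bigr|^2.
\]
The dual Haar functional used in \cite{VY} is $\tau$ twisted by the element $K_{2\rho}$ of $U_q(\fg_0)$, which accounts for the Duflo--Moore operators there. We thus recover \cite[Theorem 5.1]{VY}. The restriction $q<1$ is harmless, since $q$ and $q^{-1}$ give isomorphic compact quantum groups.

In real rank one the remainder of the regular representation is discrete. By a \emph{discrete series} we mean an irreducible subrepresentation of $L^2(G_q)$.

\begin{cor}
Let $G$ be simple of real rank one. Then the kernel of $Q$ is a direct sum of discrete series. There are no discrete series for $G=\Spin(2n+1,1)$, and infinitely many inequivalent ones in all other cases.
\end{cor}

\begin{proof}
The algebras $\CC[\bL]/(d)$ and $\H(V)/J_V$ are finite dimensional, so the complement of $\Omega$ is countable. The discrete series are the atoms of $\mu$. Each has finite mass, and none lies in $\Omega$. Now apply Theorem \ref{main}(b).
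\end{proof}

We close by verifying the parameters in \eqref{weight} for nonreduced $\Sigma$, since normalizations vary in the literature. For $i\notin I_\bullet$, project $\xi_\kappa$ to the module generated by $v_\kappa$ under the subalgebra attached to $I_\bullet\cup\{i,\bar\imath\}$. The result is invariant for the corresponding pair of rank one. So the terms of $\hat\varphi_\kappa$ with exponents in $\kappa+\mathbb R(\alpha_i)_\fa$ form a rank one spherical function, up to a monomial. Applied to Koornwinder polynomials, the same operation gives Askey--Wilson polynomials and Macdonald polynomials of type $A_1$ with the same parameters. It therefore suffices to treat rank one with $l>0$. We do this directly, following the idea of Leonard's theorem \cite{Leo}.

Here $\bL=\mathbb Z\beta$. By $W$-invariance, $P_k=\hat\varphi_{k\beta}$ is a polynomial of degree $k$ in $x=z+z^{-1}$. Put $a=p^{l+m}$, $z_k=ap^{2k}$ and $x_k=z_k+z_k^{-1}$, so that $P_k(z_0)=1$. By \eqref{top},
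\[
P_k(z_j)=\langle\xi_{j\beta}\otimes\xi_{k\beta},c_{V(k\beta),V(j\beta)}(\xi_{k\beta}\otimes\xi_{j\beta})\rangle=P_j(z_k).
\]
The $P_k$ are orthogonal for $\phi$, with squared norms $1/\dim_qV(k\beta)$. Evaluate their three term recurrence at $z_j$ and use this symmetry. We get
\begin{equation}\label{rec}
(x_j-x_0)P_j(z_k)=A_k\bigl(P_j(z_{k+1})-P_j(z_k)\bigr)+C_k\bigl(P_j(z_{k-1})-P_j(z_k)\bigr),
\end{equation}
where $C_0=0$, $A_k\ne0$ and $A_k/C_{k+1}=D^\beta(z_{k+1})/D^\beta(z_k)$. Choose $a_1,a_2,a_3$ with product $ap^2$ such that
\[
A(z)=\frac{(1-az)(1-a_1z)(1-a_2z)(1-a_3z)}{a(1-z^2)(1-p^2z^2)}
\]
takes the values $A_0,A_1$ at $z_0,z_1$. The Askey--Wilson operator
\[
P\mapsto A(z)(P(p^2z)-P(z))+A(z^{-1})(P(p^{-2}z)-P(z))
\]
has an eigenpolynomial $\tilde P_j$ of each degree $j$, with eigenvalue $x_j-x_0$. It satisfies \eqref{rec} with coefficients $A(z_k)$ and $A(z_k^{-1})$.

We compare the two systems. The case $(j,k)=(1,0)$ shows that $\tilde P_1$ is proportional to $P_1$, and then $(1,1)$ gives $C_1=A(z_1^{-1})$. The cases $(2,0)$ and $(2,1)$ show that $\tilde P_2$ is proportional to $P_2$. The equations for $j=1,2$ now give $A_k=A(z_k)$ and $C_k=A(z_k^{-1})$ for all $k$. Hence the $P_j$ are Askey--Wilson polynomials with parameters $a,a_1,a_2,a_3$ and base $p^2$. By \eqref{Dbeta}, the formula for $A_k/C_{k+1}$ becomes
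\[
\prod_{i=1}^3\frac{1-a_iz}{1-p^2z/a_i}\doteq\frac{(1-p^{l+1}z)(1+p^mz)}{(1-p^{1-l}z)(1+p^{2-m}z)}.
\]
For $m>1$ this forces $\{a_1,a_2,a_3\}=\{p^{l+1},-p^m,-p\}$, as required.

For $m=1$ the algebra is $\mathfrak{su}(n,1)$ with $n=l+1$ and $p=q$. After renumbering we obtain $a_1=a$ and $a_2a_3=p^2$. Let $e_0,\dots,e_n$ be the orthonormal weight basis of the vector representation. There is a $B$-stable line spanned by a unit vector $u=u_0e_0+u_ne_n$. The equations $B_1u=0=B_n^*u$ and $|\varsigma_1|=|\varsigma_n|$ give $|u_0/u_n|^2=p^{n-1}$. Subtract a scalar from $uu^*$ to obtain $S$ with $\tr_q(S)=0$. Then $\zeta_S$ is proportional to $\xi_\beta$, so $\varphi_\beta(K_\lambda)=\tr_q(SK_\lambda SK_{-\lambda})/\tr_q(S^2)$. The coefficient of $z$ in $P_1$ is $1/A_0$, and therefore
\[
A_0=\frac{\tr_q(S^2)}{|u_0u_n|^2}=\frac{(1-p^{2n})(1+p^{n+1})^2}{p^n(1-p^{2n+2})}.
\]
Comparison with $A(z_0)$ gives $a_2=a_3=-p$, again in agreement with \eqref{weight}.

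\end{document}
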